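\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
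\newcommand{\lct}{\operatorname{lct}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Obstructions to parametrizing dihedral fields]
{Obstructions to parametrizing dihedral fields and torsion in quadratic class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Davenport--Heilbronn theorem and the Shintani zeta functions both come from the
parametrization of cubic fields by binary cubic forms. Cohen, Rubinstein-Salzedo, and Thorne
extended the Ohno--Nakagawa relations to $D_\ell$-fields, and observed that no such
parametrization is available for $\ell>3$.

We show that for $\ell\ge7$ there is no algebraic parametrization, even if one allows it to miss
all but a power-saving proportion of the fields. Precisely, let $A$ be an abelian group of odd
order other than $0$, $\Z/3$, $\Z/5$, and $(\Z/3)^2$. There is an absolute constant $\delta>0$ such
that, for large $g$, every subvariety of codimension at most $\delta g$ in the moduli space of genus $g$
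hyperelliptic curves with a copy of $A$ in the Jacobian is of general type. For $A=\Z/5$ and odd
$g\ge5$ we show that this moduli space is uniruled, so the bound $\ell\ge7$ in the theorem is sharp.
\end{abstract}

\maketitle

\section{Introduction}
Write $\Cl(D)$ for the class group of the quadratic field of discriminant $D$. For an odd prime
$\ell$, its subgroups of index $\ell$ correspond to the $D_\ell$-fields of discriminant
$D^{(\ell-1)/2}$. When $\ell=3$ they were counted by Davenport and Heilbronn.

\begin{theorem}\cite{DH}
The average of $|\Cl(D)[3]|$ is $2$ over negative fundamental discriminants, and $4/3$ over
positive ones.
\end{theorem}

The proof uses the fact that cubic rings are parametrized by binary cubic forms, whose four
coefficients may be chosen freely. The same fact gives Shintani's zeta functions \cite{Sh} their
functional equation, and it was in these zeta functions that Ohno \cite{O} found the reflection
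identity proved by Nakagawa \cite{N}. Cohen, Rubinstein-Salzedo, and Thorne \cite{CRT} generalized
that identity, for fundamental discriminants, to one between $D_\ell$- and $F_\ell$-fields. They
pointed out that for $\ell>3$ they had nothing to put in the place of the binary cubic forms or of their
zeta functions. O'Dorney \cite{OD1,OD2} has since found reflection identities in other spaces of
forms, related to $2$- and $3$-torsion. A space of forms for $\ell$-torsion would be the natural way to approach the
prediction of Cohen and Lenstra \cite{CL} for the average of $|\Cl(D)[\ell]|$.

We prove here that no such space exists for $\ell\ge7$. More generally, we exclude it for
every nontrivial moment of the Cohen--Lenstra distribution other than those indexed by $\Z/3$, $\Z/5$, and
$(\Z/3)^2$.

\medskip
To make this precise we use the usual dictionary with function fields. A quadratic field of
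discriminant about $q^n$ corresponds to a hyperelliptic curve $Y\colon y^2=D(t)$, where $D$ is a
squarefree binary form of degree $n=2g+2$. For a finite abelian group $A$ of odd order, let
$\HH_g(A)$ be the coarse moduli space over $\C$ of pairs $(Y,\iota)$, with $Y$ hyperelliptic of genus
$g$ and $\iota\colon A\hookrightarrow\Jac(Y)$. It has dimension $2g-1$. Up to changes of the
coordinate $t$, it is the Hurwitz space whose points are counted in \cite{EVW,LLe}. The $F_\ell$-fields of
\cite{CRT} become dihedral over $\Q(\zeta_\ell)$, so $\HH_g(\Z/\ell)$ is the geometric counterpart of both sides of
their identity.

A parametrization such as that by binary cubic forms consists of polynomial identities. It therefore
continues to work when the coefficients are taken to be polynomials in $t$, and then gives a
rational map from a vector space to $\HH_g(A)$. For $A=\Z/3$ this is the classical proof that
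$\HH_g(\Z/3)$ is unirational. Our main result says that in almost all other cases the image of such a map must be small.
Recall that a variety is \emph{of general type} if a smooth projective model has big canonical
class. In positive dimension such a variety is not covered by rational curves.

\begin{theorem}\label{thm:main}
There are absolute constants $\delta>0$ and $g_0$ with the following property. Let $A$ be an abelian
group of odd order other than $0$, $\Z/3$, $\Z/5$, and $(\Z/3)^2$, and let $g\ge g_0$. Then every
irreducible subvariety of $\HH_g(A)$ of codimension at most $\delta g$ is of general type.
\end{theorem}

This applies to $A=\Z/\ell$ for every prime $\ell\ge7$. It fails for $\ell=3$, as we have just seen, and also for
$\ell=5$:

\begin{theorem}\label{thm:five}
For every odd $g\ge5$, the variety $\HH_g(\Z/5)$ is uniruled.
\end{theorem}

Here is a consequence for spaces of forms. Put $\Ahat=\operatorname{Hom}(A,\Q/\Z)$ and
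$G=\Ahat\rtimes\{\pm1\}$, and call the elements of $G\setminus\Ahat$ \emph{reflections}. Let
$\Delta\in\C[x_1,\dots,x_r]$ be squarefree, and homogeneous of degree $d$ for some positive
integer weights $w_i$. We say that $\Delta$ \emph{carries $A$} if the complement of $\Delta=0$ has a connected
\'etale $G$-cover whose inertia along each component of $\Delta=0$ is generated by a reflection.
The discriminant of a binary cubic form carries $\Z/3$. The polynomial $x_1^2-4x_2^\ell$ carries
$\Z/\ell$, and lies behind the constructions in \cite{AC,So} of roughly $X^{1/2}$ quadratic fields with
$|D|\le X$ and class number divisible by $\ell$.

\begin{corollary}\label{cor:poly}
Let $A$ be as in Theorem \ref{thm:main}, and suppose that $\Delta$ carries $A$. Let $n=dm$ be even and
larger than an absolute constant. As the $x_i(t)$ range over the binary forms of degree $w_im$, the forms
$\Delta(x_1(t),\dots,x_r(t))$ lie in a subvariety of dimension at most $(1-\delta/3)n$ of the space
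of binary forms of degree $n$.
\end{corollary}

The bound does not depend on $A$, $\Delta$, or the number of variables. Under the dictionary it says
that such a construction reaches at most $X^{1-\delta/3}$ of the discriminants up to $X$, whereas
Cohen and Lenstra predict that a positive proportion of the class groups contain $A$.

The Bombieri--Lang conjecture asserts that the rational points of a positive-dimensional variety of general type over a number
field are not Zariski dense. It gives a second consequence.

\begin{corollary}\label{cor:lang}
Assume the Bombieri--Lang conjecture, and let $A$ and $g$ be as in Theorem \ref{thm:main}. For every
number field $F$, the hyperelliptic curves $Y/F$ of genus $g$ with $A\subseteq\Jac(Y)(F)$ lie in a
closed subset of the moduli space of dimension less than $(2-\delta)g$.
\end{corollary}

The closest earlier results that we know of concern the canonical class of a whole moduli space, rather than of its
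subvarieties. These include the work of Farkas and Mullane \cite{FM} on simply branched covers, of
Alexeev, Donagi, Farkas, Izadi, and Ortega \cite{ADFIO} on $W(E_6)$-covers with $24$ branch points, and of
Barros and Mullane \cite{BM} on pointed hyperelliptic curves. As far as we are aware, Theorem
\ref{thm:main} is new even in codimension zero.

\medskip
{\itshape Further directions.}
Our results are geometric. They do not bear on the truth of the Cohen--Lenstra predictions, and they do not exclude
a zeta function for $D_\ell$-fields whose good properties have some source other than a
parametrization. We have not decided whether $\HH_g(\Z/5)$ is unirational, and we leave the case $(\Z/3)^2$
open. These are exactly the two groups for which the estimate in Lemma \ref{lem:average} is borderline,
and so they seem the best places to look for new parametrizations.

The value of $\delta$ produced by the proof is very small. The polynomial $x_1^2-4x_2^\ell$ gives unirational families of
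dimension at least $g-2$, so $\delta$ cannot exceed $1$. It would be interesting to know whether any
$\delta<1$ works for large $\ell$, as this would explain the exponent $1/2$ in \cite{AC,So}.

\medskip
{\itshape Methods of proof and summary of the paper.}
We bound from below the degree of the canonical class of a subvariety $W$ on a curve $C\subset W$. Over $C$, the branch points
sweep out a curve $B$ in a ruled surface. Simple vertical tangents of $B$ lower the canonical
degree, and its singular points tend to raise it. We must therefore show that a curve whose complement has
a dihedral cover is very singular, a statement in the spirit of Nori's work \cite{No}.

We do this with the Bogomolov discriminants of vector bundles attached to the cover. These are the
classes that Deopurkar and Patel \cite{DP} and van der Geer and Kouvidakis \cite{GK} use to compute Maroni divisors. The obvious
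bundles, of rank two, give no margin when four branch points collide, and we introduce bundles of rank three to
supply one. On a subvariety these bundles need not be balanced, and we control them by an
isomonodromy argument of the kind used in \cite{BHH,LLi,Mo}. Passing to subvarieties
through the positivity of a cotangent bundle is an idea of Ein \cite{E} and Voisin \cite{V}, and Lemma
\ref{lem:order} includes a form of the Reid--Tai criterion (see \cite{HM}).

Section \ref{sec:prelim} collects the tools we need. Section \ref{sec:ineq} proves the main inequality,
Proposition \ref{prop:ineq}, and Section \ref{sec:proofs} deduces Theorem \ref{thm:main} and its corollaries. Section
\ref{sec:five}, which can be read on its own, proves Theorem \ref{thm:five}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:proofs}, $A$ is as in Theorem \ref{thm:main}, $n=2g+2$, and
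$W\subseteq\HH_g(A)$ is irreducible of codimension $c\le\delta g$. We fix
\[
\lambda=\frac1{200}\;,\qquad\theta=\frac{\lambda}{100}\;,\qquad\kappa_0=\frac4\theta\;.
\]
We then take $\eps$, $\eta$, $\delta$, and $1/n$ to be positive, with each sufficiently small in terms of the
ones before it. In particular $c+1\le\delta n$. Implied constants are absolute, and do not depend on
$\eps$, $\eta$, or $\delta$.

\subsection{Group theory}
Since $|A|$ is odd, all reflections of $G$ are conjugate, and each has a centralizer of order $2$. We regard
$\chi\in A$ as a character $\Ahat\to\Q/\Z$. For $\chi\ne0$ it induces an irreducible two-dimensional representation
$\rho_\chi$ of $G$. Define $f$ on $\Q/\Z$ by $f(\alpha)=4\alpha(1-\alpha)$ for $0\le\alpha<1$.

The hypothesis on $A$ enters only through the following lemma.

\begin{lemma}\label{lem:average}
There is a probability distribution on the nonzero $\chi\in A$ such that, for every
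$\gamma\in\Ahat$, of order $h$ say,
\[
\EE\,f(\chi(\gamma))\le\frac{44}{45}\Big(1-\frac1h\Big)\;.
\]
\end{lemma}

\begin{proof}
We may assume $h\ge3$. The mean of $f$ on $\frac1h\Z/\Z$ is $\frac23(1-h^{-2})$. So for the uniform
distribution, the ratio of the left side to $1-1/h$ is
\[
\frac23\Big(1+\frac1h\Big)\frac{|A|}{|A|-1}\;.
\]
This is at most $44/45$ when $|A|\ge11$, and is $8/9$ when $|A|=7$. (It equals $1$ for $\Z/5$ and
$(\Z/3)^2$.) For $A=\Z/9$, spread mass $1/2$ evenly over the elements of order $3$, and mass $1/2$ over those of
order $9$. The ratio is then $2/3$ for $h=3$ and $8/9$ for $h=9$.
\end{proof}

\subsection{Background on pointed rational curves}\label{ss:trees}
For the facts recalled here see \cite{ACG,KM}. Let $C$ be a smooth projective complex curve with
function field $K$, and let $D$ be a squarefree binary form of degree $n$ over $K$. Take a finite Galois
cover $C'\to C$, with function field $K'$, over which $D$ splits. We enlarge $C'$ whenever convenient, and divide all degrees and
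intersection numbers by $[K':K]$. On a $G$-cover we also divide them by $|G|$.

Let $S\to C'$ be the stable model of $\PP^1$ marked at the roots of $D$. Write $\Sigma$ for the sum of the
marked sections, $\omega$ for the relative dualizing class, and $\Psi=\omega+\Sigma$. Then $\Psi$ is nef, has degree
$n-2$ on fibers, and satisfies $\Psi\cdot\Sigma=0$. The direct image $\Omega$ of $\omega+\Psi$ on $C'$ is the
pullback of the logarithmic cotangent bundle of $\Mbar_{0,n}$, which is generated by logarithmic
derivatives of cross-ratios. We put
\[
\psi=-\Sigma^2\;,\qquad\kappa=\Psi^2=\deg\Omega\;.
\]
The number $\kappa$ is the degree on $C$ of an ample $\Q$-divisor on $\Mbar_{0,n}/S_n$.

At $p\in C$ let $s$ be a local parameter, and let $v$ be the valuation on Puiseux series with $v(s)=1$. Let $T_p$
be the dual tree of a fiber of $S$ above $p$. An edge $e$ has \emph{length} $|e|$ if its node has the local
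equation $z_1z_2=s^{|e|}$. Let $k_e\le n/2$ be the number of marked points on the smaller side of $e$, and put
$u_e=k_e(n-k_e)/(n-1)$. Then $\psi=\sum\psi_p$ and $\kappa=\sum\kappa_p$, where
\begin{equation}\label{eq:psikappa}
\psi_p=\sum_{e\in T_p}|e|\,u_e\;,\qquad
\kappa_p=\sum_{e\in T_p}|e|(u_e-1)=\sum_{e\in T_p}|e|\frac{(k_e-1)(n-k_e-1)}{n-1}\;.
\end{equation}

A $\Q$-divisor $\Phi$ supported above $p$ is given by its multiplicities, which we view as a function
$\phi$ on $T_p$, linear on edges, with $\phi=1$ for the divisor of $s$. We have
\begin{equation}\label{eq:vertical}
\Phi^2=-\sum_e|e|\,\phi'(e)^2\;,\qquad\Phi\cdot\Sigma=\sum_w n_w\phi(w)\;,\qquad
\Phi\cdot\Psi=\sum_w(n_w+d_w-2)\phi(w)\;,
\end{equation}
where the vertex $w$ carries $n_w$ marked points and $d_w$ edges. On any semistable model of $\PP^1$, a $\Q$-divisor $\xi$ of
degree zero on the generic fiber is numerically equivalent to a vertical one, and so
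\begin{equation}\label{eq:energy}
-\xi^2=\sum_p\sum_e|e|\,\xi(e)^2\;.
\end{equation}
Here $e$ runs over the edges of that model, and $\xi(e)$ is the total degree of $\xi$ on one side of $e$.

\subsection{Plane curve singularities}\label{ss:germs}
Let $D(s,t)=0$ be a reduced germ at $x=(0,0)$ which does not contain the line $s=0$. Suppose that it has
$k_x\ge2$ Puiseux roots $t_i$ with $v(t_i)>0$. A \emph{cluster} is a set $e$ of $k_e\ge2$ of these roots cut
out by a disc. Its \emph{depth} $\beta_e$ is the least valuation of a difference of two of its elements. Its
\emph{length} $|e|$ is $\beta_e$ minus the depth of the next larger cluster, or $\beta_e$ if there is none.
Put
\begin{align*}
P_x&=\sum_e|e|(k_e-1)\;,&Q_x&=\sum_e|e|k_e(k_e-1)\;,\\
I_x&=\sum_e|e|\Big(\frac{k_e}2-1\Big)\;,&\Lambda_x&=\sum_{k_e\le6}|e|\;.
\end{align*}
We call the germ \emph{simple} if it is smooth or of type $A$, $D$, or $E$.

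\begin{lemma}\label{lem:germs}
\begin{enumerate}[(1)]
\item We have $P_x\ge1/2$ and $Q_x\ge2P_x$.
\item If the germ has type $A_{N-1}$, or has type $E_6$ and $N=6$, then $P_x+Q_x/2\ge N$.
\item If the germ is not simple, then $I_x+\theta\Lambda_x\ge1+\theta/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every root has valuation at least $1/k_x$, so the largest cluster has length at least $1/k_x$. This gives (1).

A disc $v(t-t_0)\ge\beta$, with $v(t_0)>0$ and $\beta\in\Q_{>0}$, defines a divisorial valuation
centered at $x$, and every such valuation with $v(s)=1$ arises in this way. Its log discrepancy is $1+\beta$, as one
sees by adjoining a root of $s$, after which it is monomial. Its value on $D$ is $\int_0^\beta k(b)\,db$, where
$k(b)$ is the number of roots with $v(t_i-t_0)\ge b$. Hence the log canonical threshold of the germ is
\begin{equation}\label{eq:lct}
\lct=\min\frac{1+\beta}{\int_0^\beta k(b)\,db}\;,
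\end{equation}
the minimum being over all discs. We use the standard facts \cite{Ko} that $\lct=\frac12+\frac1N$ for $A_{N-1}$, and
that $\lct>\frac12$ if and only if the germ is simple.

For (2), suppose that the cluster $e$ splits into $\nu_e+1$ maximal proper subclusters or single roots. Then
$\sum_{e\subseteq e'}\nu_e=k_{e'}-1$. Apply \eqref{eq:lct} to the smallest disc containing $e$, multiply by
$\nu_e$, and sum. This gives $k_x-1+P_x\ge\lct\cdot Q_x$. Also $Q_x=\sum_{i\ne j}v(t_i-t_j)$ is the intersection number
of $D$ and $\partial D/\partial t$, which equals $\mu+k_x-1$ by Teissier's lemma \cite{T}, where $\mu$ is the Milnor
number. Therefore
\[
P_x+Q_x/2\ge\mu+(\lct-\tfrac12)Q_x\;.
\]
For $E_6$ this is at least $6$. For $A_{N-1}$ it is at least $N$, because $Q_x\ge\mu+1=N$.

For (3), some disc has $\int_0^\beta(k(b)/2-1)\,db\ge1$ by \eqref{eq:lct}, so $I_x\ge1$. It remains
to treat the case $\Lambda_x\le1/100$. Let $j$ be the number of roots of valuation at least $1$, and let $m$ be the sum of the
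valuations of the others. The tangent cone is $s^m$ times a form of degree $j$ prime to $s$, and $m+j\ge3$. If $j\ge2$, the
clusters have total length at least $1$, so $I_x\ge\frac52\cdot\frac{99}{100}$. Otherwise $m\ge3$, since
$(m,j)=(2,1)$ gives a germ of type $D$. A root of valuation less than $1$ has a conjugate of the same valuation, so
$\sum|e|k_e\ge m$. As $k/2-1\ge5k/14$ for $k\ge7$, we get $I_x\ge\frac5{14}(3-\frac6{100})=\frac{21}{20}$.
\end{proof}

\subsection{Vector bundles attached to dihedral covers}\label{ss:bundles}
A pair $(Y,\iota)$ determines a connected \'etale $\Ahat$-cover $Z\to Y$. The map $Z\to\PP^1$ is a $G$-cover, with
inertia generated by a reflection above each of the $n$ branch points.

Fix $\chi\ne0$. For each reflection $\tau$, choose eigenvectors $f_\pm(\tau)$ of $\rho_\chi(\tau)$ with eigenvalues
$\pm1$, in such a way that $f_+(\sigma\tau\sigma^{-1})=\sigma f_+(\tau)$ for all $\sigma\in G$. Let $f_0$ span the trivial
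representation. For $r=2,3$ we define a representation $\rho$ of dimension $r$, a basis $e_i(\tau)$, and exponents $m_i$:
\[
\begin{array}{c|c|c|c}
r&\rho&(e_i(\tau))&(m_i)\\\hline
2&\rho_\chi&(f_+,\ f_-)&(0,1)\\
3&\rho_\chi\oplus\C f_0&(f_++f_0,\ f_0,\ f_-)&(0,2,3)
\end{array}
\]
Consider the subsheaf of $\rho\otimes\OO_Z$ which is generated by the $y^{m_i}e_i(\tau)$ at each fixed point of each
$\tau$, where $y$ is a local parameter, and which is everything elsewhere. It is $G$-stable, and inertia acts trivially on its
fibers. So it is the pullback of a vector bundle $V=V_{\chi,r}$ on $\PP^1$, of degree $-\frac n2\sum m_i$.

\begin{lemma}\label{lem:balanced}
At a general point of $W$, write $V=\bigoplus\OO(d_i)$ with $d_1\ge\dots\ge d_r$. Then $d_j-d_{j+1}\le c+1$ for all $j$.
\end{lemma}

\begin{proof}
The tuples $(t_1,\dots,t_n)$ of branch points which occur near a general point of $W$ form a manifold $U$ of
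codimension $c$ in $\C^n$. After shrinking $U$, the bundles $V$ fit together into the bundle $\bigoplus\OO(d_i)$ on
$\PP^1\times U$. The trivial connection on $\rho\otimes\OO$ induces a connection $\nabla$ on this bundle, with logarithmic poles
along the divisors $t=t_i$.

Suppose that $h=d_j-d_{j+1}\ge2$, and let $V^+$ be the sum of the first $j$ summands. On a fiber $\PP^1$, the
$\nabla$-stable subbundles of $V$ correspond to subrepresentations of $\rho$. For $r=2$ there are no nontrivial ones. For $r=3$ there are
two, of slopes $-5n/4$ and $-n$, and both slopes are less than the slope $-5n/6$ of $V$. So $V^+$ is not $\nabla$-stable on the fiber.

Hence some matrix entry of the map $V^+\to(V/V^+)\otimes\Omega^1_{\PP^1\times U}(\log)$ induced by $\nabla$ is nonzero on
the fiber. This entry is a logarithmic $1$-form which vanishes to order at least $h$ along $t=\infty$. On the fiber it is
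$w(t)\,dt/D(t)$, where $D=\prod(t-t_i)$, $w\ne0$, and $\deg w\le n-2-h$. Contract it with a tangent vector
$(\dot t_i)$ to $U$. The result is a rational function of $t$, vanishing to order at least $h$ at $\infty$, with at most simple poles, and with
residue $-\dot t_i\,w(t_i)/D'(t_i)$ at $t_i$. By the residue theorem,
\[
\sum_i\dot t_i\,\frac{t_i^a\,w(t_i)}{D'(t_i)}=0\qquad(0\le a\le h-2)\;.
\]
The polynomials $t^aw$ are linearly independent and have degree less than $n$, so these are $h-1$ independent conditions on the
tangent space of $U$. Thus $h-1\le c$.
\end{proof}

\section{An inequality for families of dihedral covers}\label{sec:ineq}

Hyperelliptic curves with extra automorphisms have at most $g$ moduli, and the hyperelliptic involution
acts on $A$ by $-1$. So a general pair in $W$ has no nontrivial automorphism. Let $W^0\subseteq W$ be a smooth dense open set on which the curves have no extra
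automorphisms, the map to $M_{0,n}/S_n$ is an immersion, and the bundles $V_{\chi,r}$ have constant splitting types. It
carries a universal family.

Let $C$ be a smooth projective curve whose generic point maps to $W^0$. We obtain a pair $(Y,\iota)$ over $K=\C(C)$, and by
Tsen's theorem $Y$ has an equation $y^2=D(t)$. The $G$-cover is also defined over $K$. Indeed, let $\chi$ have order
$h$, represent $\iota(\chi/2)$ by a divisor over $K$, and let $\alpha\in K(Y)$ have $h$ times this divisor. Adjoining
$(\alpha/\overline\alpha)^{1/h}$ to $K(Y)$, for $\chi$ in a basis of $A$, gives the required $G$-extension $M/K(t)$. Here the bar is the
hyperelliptic involution.

We choose a $\PP^1$-bundle $X\to C$ with function field $K(t)$ such that
\begin{equation}\label{eq:normal}
\text{at each $x\in X$, at most $n/2$ roots of $D$ satisfy $v(t)\ge1$,}
\end{equation}
where $t$ is a fiber coordinate vanishing at $x$. If \eqref{eq:normal} fails at some point, we replace $t$ by $t/s$. The new
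point $t=\infty$ then satisfies \eqref{eq:normal}, and the process stops because the roots are distinct.

Let $B\subset X$ be the closure of the roots of $D$, and let $Z_0$ be the normalization of $X$ in $M$. For $x$ in the fiber $X_p$, let
$k_x$ be the number of roots which specialize to $x$. We call $x$ a \emph{collision} if $k_x\ge2$. We call $p$
\emph{mild} if $\kappa_p<\kappa_0$ and $k_x\le\eta n$ for all $x\in X_p$, and \emph{severe} otherwise.

Suppose that $p$ is mild. Then $X_p$ is a vertex of $T_p$, and the edges of $T_p$ are the clusters at the collisions, with the same
$k_e$ and $|e|$. By \eqref{eq:psikappa},
\begin{equation}\label{eq:mild}
(1-2\eta)\sum_xP_x\le\kappa_p\le\sum_xP_x\;,\qquad\psi_p\le\sum_e|e|k_e\;.
\end{equation}
By Lemma \ref{lem:germs}(1) there are at most $4\kappa_0$ collisions, and so they involve at most $n/4$ of the roots.

We call a mild point \emph{ramified} if $Z_0\to X$ is ramified along $X_p$. The decomposition group of $X_p$ contains a reflection,
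since $X_p$ meets $B$ transversally somewhere. It also centralizes the inertia group. So in the ramified case both groups have order $2$.

If $p$ is mild and unramified, we sort the collisions $x\in X_p$ into three types, according to the stabilizer $G_x$ of a point of
$Z_0$ above $x$:
\begin{enumerate}[(a)]
\item $|G_x|=2$;
\item $|G_x|>2$, and the germ of $B$ at $x$ is simple;
\item $|G_x|>2$, and the germ of $B$ at $x$ is not simple.
\end{enumerate}

\begin{lemma}\label{lem:typeb}
At a point of type \textup{(b)}, the group $G_x$ is dihedral of order $2h$, with $h\ge3$. The germ of $Z_0\to X$ is the pullback of the
quotient map $(z_1,z_2)\mapsto(z_1^h+z_2^h,\ z_1z_2)$ along a finite map, of degree $m$ say. Putting $N_x=mh$, either $B$ has type
$A_{N_x-1}$, or it has type $E_6$ and $N_x=6$.
\end{lemma}

\begin{proof}
The group $G_x\cap\Ahat$ is a nontrivial abelian quotient of odd order of the local fundamental group of the rational
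double point $y^2=D$. So either the type is $A_{N-1}$ and this group is cyclic of order $h\mid N$, or the type is $E_6$ and the group
has order $h=3$. In both cases the quotient of that order is unique. The quotient map in the statement is branched along
$q_1^2=4q_2^h$. Pulling it back by $q_2=w^{N/h}$, respectively $q_1=w^2$, gives the required cover.
\end{proof}

The following inequality is the main step in the proof of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:ineq}
We have $\sum_{p\in C}M_p\ge0$, where
\[
M_p=\begin{cases}
\frac12\psi_p-\theta\sum_{k_e\le6}|e|&\text{ if $p$ is severe}\;,\\[2pt]
\frac12\psi_p-\frac n4&\text{ if $p$ is mild and ramified}\;,\\[2pt]
\sum_xM_x&\text{ if $p$ is mild and unramified}\;.
\end{cases}
\]
The last sum is over the collisions in $X_p$, and
\[
M_x=\begin{cases}
-\big(\frac12-O(\delta)\big)Q_x&\text{ in type \textup{(a)}}\;,\\[2pt]
-\big(\frac12-\lambda-O(\delta)\big)Q_x+\frac{44}{45}(N_x-1)&\text{ in type \textup{(b)}}\;,\\[2pt]
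\frac12\sum_e|e|k_e-\theta\Lambda_x&\text{ in type \textup{(c)}}\;.
\end{cases}
\]
\end{proposition}

\begin{proof}
Fix $\chi\ne0$ and $r\in\{2,3\}$. Let $Z'$ be the normalization of the stable model $S$ in $MK'$. For large $C'$, the map
$Z'\to S$ is a family of admissible $G$-covers \cite{ACV}. We extend $V_{\chi,r}$ to $Z'$, and compute its discriminant in two ways.

\smallskip
\emph{Step 1: vertical divisors.}
For a collision $x$ of type (a) or (b), let $\Phi_x$ be the part of the pullback of $B$ to $S$ which lies over $x$. Its function
$\phi$ vanishes at the vertex $X_p$ and has slope $k_e$ along each cluster $e$ at $x$. By \eqref{eq:vertical},
\begin{equation}\label{eq:phix}
2\,\Phi_x\cdot\Sigma+\Phi_x^2=\sum_e|e|k_e^2\;,\qquad\Phi_x\cdot\Psi=Q_x\;.
\end{equation}
For a mild ramified $p$, let $\Phi_p$ have $\phi=1/2$ at the vertex $X_p$, and $\phi=0$ at all other vertices. At least $3n/4$ marked
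points lie on this vertex, and the edge leading to a collision $x$ has length at least $1/k_x$. Hence
\begin{equation}\label{eq:phip}
2\,\Phi_p\cdot\Sigma+\Phi_p^2\ge\frac{3n}4-\frac n{16}\;,\qquad\Phi_p\cdot\Psi\le\frac n2\;.
\end{equation}
Let $\Phi$ be the sum of all the $\Phi_p$, the $\Phi_x$ of type (a), and, if $r=2$, the $\Phi_x$ of type (b). These have disjoint
supports. Let $R$ be half the pullback of $\Sigma+\Phi$ to $Z'$. It is a Cartier divisor for large $C'$.

\smallskip
\emph{Step 2: the bundle and its Chern classes.}
We label points in the support of $R$ by reflections. A ramification section is labelled by its inertia. A point over a collision
of type (a) is labelled by the stabilizer of its image in $Z_0$. The components above a mild ramified fiber $X_p$ are disjoint, and each is
labelled by its stabilizer. These stabilizers have order $2$ and contain the inertia of every section they meet. So the labelling
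is locally constant and $G$-equivariant, except that for $r=2$ it is undefined over the collisions of type (b).

Define $E\subseteq\rho\otimes\OO_{Z'}$ to be $\bigoplus_i\OO(-m_iR)\,e_i(\tau)$ near the points labelled $\tau$, and
$\rho\otimes\OO_{Z'}$ away from $R$. If $r=2$ and $x$ has type (b), then over a neighborhood of $x$ we let $E$ be the pullback of
$(\rho\otimes\OO_{Z_0})^G$, which is a reflexive and hence locally free sheaf on $X$. These definitions agree on overlaps. We obtain a
$G$-equivariant vector bundle $E$ extending the pullback of $V_{\chi,r}$, with $c_1(E)=-(\sum m_i)R$.

Put $\operatorname{disc}E=2c_2(E)-(1-\frac1r)c_1(E)^2$. For $r=3$ the Chern roots of $E$ are $0$, $-2R$, $-3R$, and so
\begin{equation}\label{eq:disc3}
\tfrac37\operatorname{disc}E=-\tfrac12(\Sigma+\Phi)^2\;.
\end{equation}

For $r=2$, a general linear form on $\rho$ gives a section of $E^\vee$ which can vanish only over collisions of type (b). There the
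bundle and the section come from $Z_0$, so we may compute $c_2(E)$ by counting zeros on $Z_0$. Use the notation of Lemma \ref{lem:typeb}, let
$\gamma_x\in\Ahat$ multiply $z_1$ by $e^{2\pi i/h}$, and write $\pm\chi(\gamma_x)=a/h$ with $0\le a<h$. For the appropriate sign, the bundle is generated by
$(z_1^a,z_2^a)$ and $(z_2^{h-a},z_1^{h-a})$. So the section has a zero of multiplicity $ma(h-a)$ at each of the $|G|/2h$ points
above $x$. After division by $|G|$, the contribution to $8c_2(E)$ is $N_xf(\chi(\gamma_x))$. Thus
\begin{equation}\label{eq:disc2}
4\operatorname{disc}E=-\tfrac12(\Sigma+\Phi)^2+\sum_{x\text{ of type (b)}}N_xf(\chi(\gamma_x))\;.
\end{equation}

\smallskip
\emph{Step 3: reduction to line bundles.}
Split $V_{\chi,r}$ on the generic fiber as in Lemma \ref{lem:balanced}, and take the flag of partial sums. Normalize the closure of its
graph in the flag bundle of $E$, and divide by $G$. After enlarging $C'$, the result is dominated by a semistable model $S_1\to S$,
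with the marked sections in its smooth locus, whose normalization $Z_1$ in $MK'$ is again admissible. On $Z_1$ the flag extends to a flag of
subbundles of $E$, with equivariant line bundles $\LL_1,\dots,\LL_r$ as successive quotients.

Regard $\xi_i=c_1(\LL_i)-c_1(E)/r$ as a $\Q$-divisor class on $S_1$. Then $\sum\xi_i=0$ and
$\operatorname{disc}E=-\sum\xi_i^2$. The degrees $b_i$ of the $\xi_i$ on the generic fiber are nonincreasing, and are $O(\delta n)$ by Lemma
\ref{lem:balanced}. The classes $\tilde\xi_i=\xi_i-b_i\Psi/(n-2)$ have degree zero, and since $\Psi^2\ge0$,
\[
\operatorname{disc}E\ge-\sum_i\tilde\xi_i^2-\frac2{n-2}\sum_ib_i\,\xi_i\cdot\Psi\;.
\]
Now $\LL_1\otimes\dots\otimes\LL_j$ is a subsheaf of the trivial bundle $\wedge^j\rho\otimes\OO$, so it has nonpositive intersection with the nef
class $\Psi$. Since $\Sigma\cdot\Psi=0$, it follows that $(\xi_1+\dots+\xi_j)\cdot\Psi\le\frac52\,\Phi\cdot\Psi$. Summation by parts gives
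$\sum b_i\,\xi_i\cdot\Psi\le\frac52(b_1-b_r)\,\Phi\cdot\Psi$. By \eqref{eq:energy}, therefore,
\begin{equation}\label{eq:lower}
\operatorname{disc}E\ge\sum_p\sum_{e'}|e'|\sum_i\tilde\xi_i(e')^2-O(\delta)\,\Phi\cdot\Psi\;,
\end{equation}
where $e'$ runs over the edges of $S_1$.

\smallskip
\emph{Step 4: integrality.}
Call an edge $e$ of $S$ \emph{small} if $k_e\le6$ and it lies either over a severe point or over a collision of type (c). In
$S_1$ it is divided into edges $e'$ of total length $|e|$. On the smaller side of any such $e'$, the classes $\Sigma$, $\Psi$, and $\Phi$ have degrees
$k_e$, $k_e-1$, and $0$.

Let $\gamma$ be the standard generator of the stabilizer of a node of $Z_1$ above $e'$. Near this node $E=\rho\otimes\OO$, so $\gamma$
acts on the fibers of the $\LL_i$ by the eigenvalues $e^{2\pi i\alpha_i}$ of $\rho(\gamma)$. The stabilizers of the marked points act trivially on these
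bundles. By Riemann--Roch for twisted curves \cite[\S7]{AGV}, the degree of $\LL_i$ on the smaller side of $e'$ is congruent to
$\pm\alpha_i$ modulo $\Z$, because the contributions of the two branches cancel at every other node. Hence
\[
\tilde\xi_i(e')\in\pm\alpha_i+\frac{k_e}{2r}\sum_jm_j+O(\delta)+\Z\;.
\]

If $r=3$, then some $\alpha_i$ is zero and the middle term is $5k_e/6$. So for $k_e\in\{3,4,5\}$,
\begin{equation}\label{eq:int3}
\tfrac37\sum_i\tilde\xi_i(e')^2\ge\tfrac1{84}-O(\delta)\;.
\end{equation}
If $r=2$ and $k_e\in\{2,6\}$, then $\gamma$ is a product of an even number of reflections. So $\gamma\in\Ahat$, the $\alpha_i$ are
$\pm\chi(\gamma)$, and the middle term is $\frac12$ modulo $\Z$. This gives
\begin{equation}\label{eq:int2}
4\sum_i\tilde\xi_i(e')^2\ge2\big(1-f(\chi(\gamma))\big)-O(\delta)\;.
\end{equation}
Here $\gamma$ is, up to sign, the monodromy around $e$, which does not depend on $\chi$. By Lemma \ref{lem:average}, the expectation of the right side of
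\eqref{eq:int2} is at least $\frac2{45}-O(\delta)$.

\smallskip
\emph{Step 5: conclusion.}
Take $4(1-\lambda)$ times \eqref{eq:lower} for $r=2$, add $\frac37\lambda$ times \eqref{eq:lower} for $r=3$, and take the
expectation over $\chi$. On the right we keep only the small edges. By \eqref{eq:int3} and \eqref{eq:int2}, each contributes at least
$\theta|e|$. By \eqref{eq:phix}--\eqref{eq:disc2} and Lemma \ref{lem:average}, the left side is at most
\[
\frac\psi2-\sum_{p\text{ ramified}}\frac{11n}{32}-\frac12\sum_{\text{(a)}}\sum_e|e|k_e^2
+\sum_{\text{(b)}}\Big(\frac{44}{45}(N_x-1)-\frac{1-\lambda}2\sum_e|e|k_e^2\Big)\;.
\]
The error term is $O(\delta n)$ for each mild ramified $p$, and $O(\delta Q_x)$ for each $x$ of type (a) or (b). The proposition now
follows from \eqref{eq:mild}, together with $\sum|e|(k_e^2-k_e)=Q_x$ and $\sum|e|k_e^2\le2Q_x$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

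Let $W'$ be a smooth projective model of $W$, and let $\partial$ be a reduced divisor on $W'$ whose complement is an open subset of
$W^0$. Let $C\subset W'$ be a smooth irreducible curve which meets $\partial$ transversally, at smooth points of $\partial$. We apply
Section \ref{sec:ineq} to $C$.

Near a smooth point of $\partial$, with local equation $s$, each cross-ratio of the branch points is a rational power of $s$ times a unit, the unit being
holomorphic after adjoining a root of $s$. So pullback of forms gives a Galois-equivariant map
\[
\Omega\longrightarrow\Omega^1_{W'}(\log\partial)|_{C'}\;,
\]
which is generically surjective. Let $\NN$ be its kernel, which has rank $c$, and let $\QQ=\Omega/\NN$. Let $a_p\in\Q$ be the
valuation at $p$ of the induced rational map $\det\QQ\to K_{W'}|_{C'}$.

\begin{lemma}\label{lem:adjunction}
We have $K_{W'}\cdot C\ge\big(1-\frac{2c}{n-2}\big)\kappa+\sum_pa_p$.
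\end{lemma}

\begin{proof}
Since $K_{W'}\cdot C=\kappa-\deg\NN+\sum a_p$, we need to bound $\deg\NN$, and may assume $c>0$. The inclusion
$\det\NN\to\Omega^{\otimes c}$ gives an effective divisor of class $\sum_i(\omega+\Psi)_i-\det\NN$ on the $c$-fold fiber product of
$S$ over $C'$, where the subscript denotes pullback from the $i$th factor. Intersect it with the product $\Psi_1\cdots\Psi_c$ of nef
classes. As $(\omega+\Psi)\cdot\Psi=2\kappa$, we get $2c\kappa(n-2)^{c-1}\ge(n-2)^c\deg\NN$.
\end{proof}

\begin{lemma}\label{lem:order}
We have $a_p\ge-1$ for all $p$. Moreover $a_p\ge0$ if $X_p$ contains no collision, or if $p$ is severe and $\kappa_p<\kappa_0$.
\end{lemma}

\begin{proof}
The first claim is clear, as is the second for $p\notin\partial$. If there is no collision, the cross-ratios are single-valued units near $p$, and their
logarithmic derivatives are holomorphic on $W'$. So $a_p\ge0$.

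Now suppose that $\kappa_p<\kappa_0$ and that $k_x>\eta n$ for some $x\in X_p$. Let $\sigma$ be the generator of inertia which
multiplies $s^\beta$ by $e^{2\pi i\beta}$. Write its eigenvalues on the fiber of $\Omega$ as $e^{2\pi i\alpha}$, with \emph{exponents}
$0\le\alpha<1$. The bundle $\QQ$ has a local basis of eigenvectors, whose exponents are those of $\Omega$ with $c$ omitted. The image of an
eigenvector of exponent $\alpha$ in $\Omega^1_{W'}(\log\partial)$ is divisible by $s^\alpha$. So it suffices to prove that the
exponents of $\Omega$ have sum at least $c+1$.

Let $t$ be a fiber coordinate vanishing at $x$, and let $n'$ be the number of roots with $0<v(t)<1$. If $n'\le\eta n/2$, then by
\eqref{eq:normal} each disc $v(t)\ge\beta$ with $0<\beta\le1$ contains between $\eta n/2$ and $(1+\eta)n/2$ roots. These discs form a
path of length $1$ in $T_p$, so $\kappa_p\gg\eta n$, a contradiction. Hence $n'>\eta n/2$.

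The fiber of $\Omega$ has a $\sigma$-stable filtration. Its graded space has one line for each node of the stable curve, and for each
component the space of quadratic differentials with at most simple poles at the special points. We use the fact that the exponents in a coset of the
$q$th roots of unity have mean at least $1/4$ when $q\ge2$.

Fix $\beta\in(0,1)$, of denominator $q$, and suppose that $n_\beta>0$ roots have valuation $\beta$. Suppose that they reduce to $j$ distinct values of
$z=t/s^\beta$, the zeros of a polynomial $F$ of degree $j$. Then $\sigma$ multiplies $z$ by a primitive $q$th root of unity. So it permutes, without fixing any, the $j$
branches of the tree which contain these roots. The pieces of the graded space in these branches have total dimension at least $n_\beta-j-2$, and they contribute
at least a quarter of this to the sum of the exponents. If $j\ge4$, the component with coordinate $z$ also carries the differentials
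$z^i\,dz^2/F(z)$ for $0\le i\le j-4$. Their eigenvalues make up $j/q$ cosets with three elements removed, and so contribute at least $j/4-3$.
In all cases the total is at least $n_\beta/4-4$, which is at least $n_\beta/8$ if $n_\beta\ge32$.

Different values of $\beta$ use different pieces. Since $q\mid n_\beta$, fewer than $32^2$ of them have $n_\beta<32$. So the sum of the exponents is at
least $(n'-32^3)/8$, which exceeds $\delta n\ge c+1$.
\end{proof}

\begin{proposition}\label{prop:curve}
There is an absolute constant $\eps_1>0$ such that $K_{W'}\cdot C\ge\eps_1\kappa$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:adjunction} and Proposition \ref{prop:ineq}, we have $K_{W'}\cdot C\ge\sum_p(L_p+a_p)$, where
\[
L_p=(1-3\delta)\kappa_p-(1+\eps)M_p\;.
\]
We show that $L_p+a_p\ge\eps_1\kappa_p$ for every $p$.

Suppose first that $p$ is severe. In $L_p$, the coefficient of $|e|$ is $\theta-O(\eps)$ if $k_e=2$. If $k_e\ge3$ then $u_e\ge8/3$, and the coefficient is
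at least $(\frac15-O(\eps))(u_e-1)$. So $L_p\ge\frac\theta2\kappa_p$. If $\kappa_p\ge\kappa_0$ then
$a_p\ge-1\ge-\frac\theta4\kappa_p$, and otherwise $a_p\ge0$, by Lemma \ref{lem:order}.

If $p$ is mild and ramified, then $\kappa_p$ and $\psi_p$ are $O(1)$, and $L_p+a_p\ge n/4-O(1)\ge\kappa_p$.

Finally let $p$ be mild and unramified. If there is no collision, then $L_p=\kappa_p=0$ and $a_p\ge0$. Otherwise $a_p\ge-1$, and
\eqref{eq:mild} gives $L_p\ge\sum_xL_x$, where $L_x=(1-3\eta)P_x-(1+\eps)M_x$. So it is enough to prove that
$L_x\ge1+\eps_1P_x$ for each collision. We use the three parts of Lemma \ref{lem:germs} in turn. In type (a),
\[
L_x\ge P_x+\frac{Q_x}2+\Big(\frac\eps2-O(\eta)\Big)Q_x\ge1+\frac\eps2P_x\;.
\]
In type (b), put $T=P_x+Q_x/2$, so that $T\ge N_x\ge3$. Then
\[
L_x\ge T-2\lambda T-\frac{44}{45}(T-1)-O(\eps T)\ge1+\Big(\frac2{135}-\frac1{100}-O(\eps)\Big)T\ge1+\frac{P_x}{250}\;.
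\]
In type (c), we have $P_x\le2\kappa_0$, and so
\[
L_x\ge I_x+\theta\Lambda_x-O(\eps)\ge1+\frac\theta{200}\ge1+\frac{\theta}{400\kappa_0}P_x\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $d=\dim W$, and let $W_1$ be a smooth projective model of $W$ with a morphism to $\Mbar_{0,n}/S_n$. This morphism is generically finite,
so $\kappa$ is the degree of a big and nef class $L$ on $W_1$. Let $H$ be ample on $W_1$. We claim that
\begin{equation}\label{eq:volume}
\vol(K_{W_1}+bH)\ge\eps_1^d\,L^d
\end{equation}
for every rational $b>0$ for which $K_{W_1}+bH$ is big. The volume is continuous in $b$ and positive for large $b$, so the claim implies
that $\vol(K_{W_1})>0$, which is the theorem.

By \cite[Theorem 1.2]{BCHM}, a projective klt pair with big log canonical class has a log terminal model, on which that class is
semiample. Apply this with a general boundary equivalent to $bH$, and let $W'$ be a common resolution of $W_1$ and the model. Let $P$ be the
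pullback to $W'$ of the semiample class. Then $P^d=\vol(K_{W_1}+bH)$. The class $K_{W'}+bH-P$ is represented by a divisor which is exceptional over the model, so
$K_{W'}\cdot P^{d-1}\le P^d$.

Choose $\partial$ on $W'$. By Bertini's theorem, a general complete intersection of $d-1$ members of a base point free multiple of $P$ is a
curve to which Proposition \ref{prop:curve} applies. Using the Khovanskii--Teissier inequality \cite[\S1.6]{La}, we obtain
\[
P^d\ge K_{W'}\cdot P^{d-1}\ge\eps_1\,L\cdot P^{d-1}\ge\eps_1(L^d)^{1/d}(P^d)^{1-1/d}\;,
\]
and this is \eqref{eq:volume}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
Let $U$ be the vector space of tuples $x(t)=(x_i(t))$. The $1$-jet of $x$ at any point is arbitrary and $\Delta$ is squarefree, so
$\Delta(x(t))$ is squarefree for general $x$. Pull back the $G$-cover along $x\colon\Aff^1\to\Aff^r$. The monodromy at $\infty$ is
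a power of the class of an orbit of the weighted circle action. This class is central, and $G$ has trivial center, so the cover is unramified at $\infty$.

For $t\ne t'$, the linear map $x\mapsto(x(t),x(t'))$ is onto $\Aff^r\times\Aff^r$. So the pullback of the square of the given cover to the space of
triples $(x,t,t')$ is irreducible, which means that the cover of $\PP^1$ is connected for general $x$.

We thus have a rational map $U\dashrightarrow\HH_g(A)$. Its image is unirational, and so has dimension less than $2g-1-\delta g$ by Theorem
\ref{thm:main}. The forms defining a given curve make up a set of dimension $4$, and $2g+3-\delta g\le(1-\delta/3)n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lang}]
The space $\HH_g(A)$ is defined over $\Q$, and each such curve gives an $F$-point on it. Each component of the Zariski closure of the
$F$-points has a dense set of $F$-points. By the conjecture it is a point or is not of general type, so its codimension exceeds $\delta g$.
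\end{proof}

\section{The case $\ell=5$}\label{sec:five}

We now prove Theorem \ref{thm:five}. Write $n=4m$ with $m\ge3$. The space $\HH_g(\Z/5)$ is irreducible, because the monodromy of
hyperelliptic curves on $5$-torsion is the full symplectic group \cite{A}.

Consider binary forms $z_1,z_2$ of degree $m$ and $a,b,u,v$ of degree $2m$, with $z_1$ and $z_2$ coprime, such that
\begin{equation}\label{eq:five}
uv=bz_1^2-az_2^2\;,\qquad u^2\equiv az_1^2\pmod{z_2}\;,\qquad v^2\equiv bz_2^2\pmod{z_1}\;.
\end{equation}
These equations show that $y_1=(bu-av)/2z_2$ and $y_2=(bu+av)/2z_1$ are forms, and that
$z_2^2(y_1^2-a^2b)=z_1^2(y_2^2-ab^2)$. So there is a form $D$ of degree $4m$ with
\[
y_1^2-Dz_1^2=a^2b\;,\qquad y_2^2-Dz_2^2=ab^2\;.
\]
Call a solution \emph{good} if $D$ is squarefree and $z_1,z_2,a,b,D$ are pairwise coprime. For $m=1$, in an affine coordinate,
\begin{gather*}
z_1=t\;,\quad z_2=1\;,\quad u=t^2+t-1\;,\quad v=t^2+1\;,\quad a=t^2-t+1\;,\quad b=t^2+t+1
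\end{gather*}
is a good solution, with $4D=5t^4-2t^3-t^2-10t-3$. Pulling it back by a general map of degree $m$ gives a good solution for every $m$.

Take a good solution, let $Y$ be the curve $y^2=D$, and let $H$ be the class of a fiber of $\pi\colon Y\to\PP^1$. Since
$y_1z_2-y_2z_1=-av$ and $y_1z_2+y_2z_1=bu$, the two sections $y_i+z_iy$ vanish on the same sheet above the roots of $a$, and on opposite sheets above
the roots of $b$. Their divisors are therefore $2\mfa+\overline\mfb$ and $\mfa+2\mfb$, where $\mfa$ and $\mfb$ push forward to the divisors of $a$ and
$b$. So $L=\mfa-mH$ satisfies $2L\sim\mfb-mH$ and $5L\sim0$.

The bundle $\pi_*\OO(\mfa)$ has degree $0$. It has a nowhere vanishing section, because $\mfa$ contains no fiber, and so it is trivial. Thus
$|\mfa|$ is a pencil, and in particular $L\not\sim0$. In the same way $|\mfb|$ is a pencil. It follows that the good solutions with a given $D$ depend on at most four
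parameters: two for $\mfa$ and $\mfb$, and two for scaling $a$ and $b$. On the other hand, \eqref{eq:five} consists of $6m+1$ equations in $10m+6$
unknowns, so each component of the set of good solutions has dimension at least $4m+5$. Hence each component dominates the $(4m+1)$-dimensional space of forms $D$,
and a general point of $\HH_g(\Z/5)$ comes from a good solution.

Fix such a solution, and keep $z_1$ and $z_2$ fixed. The right sides of \eqref{eq:five} define a linear map of $(a,b)$. It is injective: the first equation forces an element of its
kernel to be a multiple of $(z_1^2,z_2^2)$, and the second forces the multiple to be zero. Eliminating $a$ and $b$ leaves $2m-1$ quadrics in the
projective space $\PP^{4m+1}$ of pairs $(u,v)$. The lines through our point in their intersection are defined by $4m-2$ equations in $\PP^{4m}$,
so they sweep out a set of dimension at least $3$.

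The good points of the intersection at which $D$ is proportional to its original value form a set of dimension at most $2$. Indeed, once
$\mfa$ and $\mfb$ are chosen, we can only multiply $a$, $b$, $D$ by scalars $\alpha$, $\beta$, $\gamma$. As $z_1$ and $z_2$ are fixed we need
$\gamma=\alpha^2\beta=\alpha\beta^2$, and this leaves finitely many possibilities for $(u:v)$. So there is a line through our point along which $D$ is not
constant up to scalars.

Let $s$ be a parameter on this line. Then $u,v$ are linear in $s$ and $a,b$ are quadratic, so $D$ has degree at most $6$ in $s$. Suppose that the curves
$y^2=D$ were all isomorphic. Since $Y$ is general, the roots of $D$ would be the images of the original roots under a unique M\"obius transformation,
rational and nonconstant in $s$. At most two roots could then be constant, so $D$ would have degree at least $n-2>6$ in $s$. This contradiction shows that the line maps to a
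nonconstant rational curve through the given general point of $\HH_g(\Z/5)$, and proves Theorem \ref{thm:five}.\qed

\begin{thebibliography}{ADFIO}

\bibitem[A]{A} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979).

\bibitem[AC]{AC} N. C. Ankeny and S. Chowla, \emph{On the divisibility of the class number of quadratic fields}, Pacific J. Math. \textbf{5} (1955).

\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba, and P. Griffiths, \emph{Geometry of algebraic curves II}, Springer, 2011.

\bibitem[ACV]{ACV} D. Abramovich, A. Corti, and A. Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003).

\bibitem[ADFIO]{ADFIO} V. Alexeev, R. Donagi, G. Farkas, E. Izadi, and A. Ortega, \emph{The uniformization of the moduli space of principally polarized abelian $6$-folds}, arXiv:1507.05710.

\bibitem[AGV]{AGV} D. Abramovich, T. Graber, and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. \textbf{130} (2008).

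\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BHH]{BHH} I. Biswas, V. Heu, and J. Hurtubise, \emph{Isomonodromic deformations of logarithmic connections and stability}, arXiv:1505.05327.

\bibitem[BM]{BM} I. Barros and S. Mullane, \emph{The Kodaira classification of the moduli of hyperelliptic curves}, with an appendix by I. Schwarz, arXiv:2106.13774.

\bibitem[CL]{CL} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. \textbf{1068}, Springer, 1984.

\bibitem[CRT]{CRT} H. Cohen, S. Rubinstein-Salzedo, and F. Thorne, \emph{Identities for field extensions generalizing the Ohno--Nakagawa relations}, Compos. Math. \textbf{151} (2015).

\bibitem[DH]{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A \textbf{322} (1971).

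\bibitem[DP]{DP} A. Deopurkar and A. Patel, \emph{Syzygy divisors on Hurwitz spaces}, arXiv:1805.00648.

\bibitem[E]{E} L. Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. \textbf{94} (1988).

\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem[FM]{FM} G. Farkas and S. Mullane, \emph{On the Kodaira dimension of Hurwitz spaces}, arXiv:2101.12264.

\bibitem[GK]{GK} G. van der Geer and A. Kouvidakis, \emph{The cycle classes of divisorial Maroni loci}, arXiv:1509.08598.

\bibitem[HM]{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem[KM]{KM} S. Keel and J. McKernan, \emph{Contractible extremal rays on $\Mbar_{0,n}$}, Handbook of moduli II, International Press, 2013.

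\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. \textbf{62}, Part 1, Amer. Math. Soc., 1997.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LLe]{LLe} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem[LLi]{LLi} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, arXiv:2202.00039.

\bibitem[Mo]{Mo} N. H. Morris, \emph{Flat vector bundles on very general curves and codimension of non-abelian Hodge loci}, arXiv:2512.08620.

\bibitem[N]{N} J. Nakagawa, \emph{On the relations among the class numbers of binary cubic forms}, Invent. Math. \textbf{134} (1998).

\bibitem[No]{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem[O]{O} Y. Ohno, \emph{A conjecture on coincidence among the zeta functions associated with the space of binary cubic forms}, Amer. J. Math. \textbf{119} (1997).

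\bibitem[OD1]{OD1} E. O'Dorney, \emph{Composed varieties and reflection theorems of Ohno--Nakagawa type}, arXiv:2111.09784.

\bibitem[OD2]{OD2} E. O'Dorney, \emph{Reflection theorems of Ohno--Nakagawa type for quartic rings and pairs of $n$-ary quadratic forms}, arXiv:2204.10924.

\bibitem[Sh]{Sh} T. Shintani, \emph{On Dirichlet series whose coefficients are class numbers of integral binary cubic forms}, J. Math. Soc. Japan \textbf{24} (1972).

\bibitem[So]{So} K. Soundararajan, \emph{Divisibility of class numbers of imaginary quadratic fields}, J. London Math. Soc. \textbf{61} (2000).

\bibitem[T]{T} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque \textbf{7--8} (1973).

\bibitem[V]{V} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. \textbf{44} (1996).

\end{thebibliography}

\end{document}
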